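\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}{\operatorname*{avg}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Local smoothing on the Heisenberg group]{Local smoothing estimates for the wave equation on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35S30, 35L05, 42B15, 42B35, 43A80}
\keywords{Local smoothing, Heisenberg group, Fourier integral operators, Besov spaces}

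\begin{abstract}
We show that, after integration in time, waves on the Heisenberg group of dimension $d$ gain the optimal $1/p$ derivatives over the sharp fixed-time $L^p$ estimate. This holds up to an arbitrarily small loss for $p\geq 2d/(d-2)$, and without loss for $d\geq5$ and $p>2(d-2)/(d-4)$. It confirms a conjecture of M\"uller, Niedorf, Seeger and Stovall, up to the endpoint regularity when $d=3$. We also show that such a gain is impossible for $2\leq p<2(d-1)/(d-2)$, so the range in Sogge's Euclidean conjecture does not carry over.
\end{abstract}

\maketitle

\section{Introduction}

The $L^p$ regularity of Euclidean waves at a fixed time was determined in 1980 by A. Miyachi \cite{Mi} and J. Peral \cite{Pe}. For $2\leq p<\infty$, a wave in $\R^d$ loses $(d-1)(\frac12-\frac1p)$ derivatives. A. Seeger, C. Sogge and E. Stein \cite{SSS} extended this to Fourier integral operators. In \cite{So}, Sogge conjectured that integration in time recovers almost $1/p$ of these derivatives when $p\geq 2d/(d-1)$, that is,
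\begin{equation}\label{sogge}
\|e^{it\sqrt{-\Delta}}f\|_{L^p([1,2]\times\R^d)}\lesssim\|(1-\Delta)^{s/2}f\|_{L^p(\R^d)}
\end{equation}
for every $s$ larger than
\[
\sigma(p):=(d-1)\Big(\frac12-\frac1p\Big)-\frac1p .
\]
T. Wolff \cite{Wo} proved this for $d=2$ and large $p$, and J. Bourgain and C. Demeter \cite{BD} for $p\geq 2(d+1)/(d-1)$. The full range is due to L. Guth, H. Wang and R. Zhang \cite{GWZ} for $d=2$, and is announced in \cite{OAI} for $d=3$. Y. Heo, F. Nazarov and A. Seeger \cite{HNS} reached the endpoint $s=\sigma(p)$ for $d\geq4$ and $p>2(d-1)/(d-3)$. Variable coefficient versions of \cite{BD} and \cite{HNS} were given by D. Beltran, J. Hickman and C. Sogge \cite{BHS} and by S. Lee and A. Seeger \cite{LS}, respectively.

Now let $L$ be the sub-Laplacian on the Heisenberg group $\HH$ of topological dimension $d=2n+1$. The corresponding Cauchy problem is
\begin{equation}\label{cauchy}
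\partial_t^2v+Lv=0,\qquad v(0)=f_0,\qquad \partial_tv(0)=f_1 .
\end{equation}
D. M\"uller and E. Stein \cite{MSt} found that the fixed-time loss is again $(d-1)(\frac12-\frac1p)$, up to the endpoint, which was later obtained by M\"uller and Seeger \cite{MSe}. A. Martini and D. M\"uller \cite{MM} treated M\'etivier groups, and the sharpness of this loss is known in great generality \cite{MMNG}.

In recent work on Bochner--Riesz means, D. M\"uller, L. Niedorf, A. Seeger and B. Stovall \cite{MNSS} use an estimate in which time is measured in $L^2([1,2])$. In analogy with \eqref{sogge}, they conjecture that for suitably large $p$ this norm can be replaced by that of $L^p([1,2])$.

There are two obstacles to applying the existing theory. First, the light cones of $L$ have a flat direction, so the curvature hypothesis of \cite{BHS} fails everywhere. Secondly, when $\sqrt L\approx2^k$, the central frequency may be as large as $2^{2k}$. The theorem of \cite{LS} tolerates the flat direction if $n\geq2$, but it only reaches central frequencies $O(2^k)$. As is emphasised in \cite{MM}, the remaining frequencies lead after rescaling to waves that travel for an unbounded time, through an unbounded number of caustics.

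Here we prove the conjectured estimate
\begin{equation}\label{main}
\|e^{it\sqrt L}f\|_{L^p([1,2]\times\HH)}\lesssim\|(1+L)^{s/2}f\|_{L^p(\HH)}
\end{equation}
in each of the cases
\begin{alignat}{3}
&n\geq1,\qquad&&\frac{2d}{d-2}\leq p<\infty,\qquad&& s>\sigma(p),\label{range1}\\
&n\geq2,&&\frac{2(d-2)}{d-4}<p<\infty,\qquad&& s=\sigma(p).\label{range2}
\end{alignat}
The data may even be taken in the larger Besov space $B^s_{p,p}$. To our knowledge, \eqref{main} was not previously known for all $s>\sigma(p)$ for any finite $p$.

We also show that \eqref{main} requires $s\geq\sigma(p)$, and that it can hold for all $s>\sigma(p)$ only if $p\geq2(d-1)/(d-2)$. This number exceeds Sogge's exponent $2d/(d-1)$. We leave open the exponents $2(d-1)/(d-2)\leq p<2d/(d-2)$, and the endpoint $s=\sigma(p)$ outside \eqref{range2}.

Our approach follows that of A. Israelsson, S. Rodr\'iguez-L\'opez and W. Staubach \cite{IRS} to global Besov estimates for hyperbolic equations. They cut each Littlewood--Paley piece of the propagator into the sectors of \cite{SSS}, on which the phase is essentially linear and the kernel is a bump function on a plate. The sectors are estimated separately, and all parameters are tracked until the pieces are summed. We use this decomposition twice: in the frequency space $\R^d$, and in the joint spectrum of $L$ and the central derivative. The second space has dimension two for every $n$. As a result, the $L^1$ norm of a single plate grows at most like $t^{1/2}$ for all times $t\geq1$ (Proposition \ref{plategrowth}), and this is slow enough to sum over the central frequencies.

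Several other ideas are borrowed. Subordination to a periodic Schr\"odinger flow comes from \cite{MSe}, and the rescaling to long times from \cite{MM}. Freezing coefficients in order to decouple is the method of \cite{BHS}. That norms built from plates suit both propagation and decoupling is a theme of H. Smith \cite{Sm} and J. Rozendaal \cite{Ro}. At the endpoint we use the density decomposition of \cite{HNS}, and sum the frequencies as M. Pramanik, K. Rogers and A. Seeger do in \cite{PRS}.

Section \ref{prelim} fixes the notation and lists the results that we quote. Section \ref{short} writes the propagator for short times as a Fourier integral operator and splits its kernel into plates. Section \ref{long} follows the plates for long times. Section \ref{spacetime} contains the space-time estimates for the localised propagators, and Section \ref{sum} assembles them into the main result (Theorem \ref{mainthm}). The necessary conditions are proved in Section \ref{sharp}. Section \ref{appl} treats \eqref{cauchy}, a maximal function and spectral multipliers.

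\section{Definitions and preliminary results}\label{prelim}

We write $A\lesssim B$ if $A\leq CB$, and $A\approx B$ if also $B\lesssim A$. Constants may depend on $n$, $p$, $\eps$, on decay exponents such as $N$, and on fixed cut-off functions. They never depend on the frequency parameter $\lambda\geq1$ or on the time $t$. A family of functions is \emph{negligible} if each Schwartz seminorm is $O(\lambda^{-N})$ for every $N$. We put
\[
\theta:=\tfrac12-\tfrac1p,\qquad \sigma:=\sigma(p)=2n\theta-\tfrac1p,\qquad \jap t:=1+|t|,\qquad \jap I:=\sup_{t\in I}\jap t .
\]

Let $J$ be the standard symplectic matrix. The group $\HH$ is $\R^{2n}\times\R$, with points $w=(x,u)$ and product $ww'=(x+x',u+u'+\frac12Jx\cdot x')$. Set
\[
X_j:=\partial_{x_j}+\tfrac12(Jx)_j\partial_u,\qquad L:=-\sum_{j=1}^{2n}X_j^2,\qquad U:=-i\partial_u .
\]
The operators $L$ and $U$ have a joint functional calculus, and $|U|\leq L$. The dilations $D_rf(x,u):=f(rx,r^2u)$ satisfy $F(L,U)=D_rF(r^2L,r^2U)D_r^{-1}$.

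We denote by $\widehat f(\eta)$, $\eta=(\xi,\mu)$, the Euclidean Fourier transform, and by $f^\mu(x)$ the transform in $u$ alone. Fourier inversion in the convolution $f*K(w)=\int f(wy^{-1})K(y)\dd y$ gives
\begin{equation}\label{conv}
f*K(w)=(2\pi)^{-d}\int e^{iw\cdot\eta}\,\widehat K(\eta_x)\,\widehat f(\eta)\dd\eta,\qquad \eta_x:=(\xi+\tfrac\mu2Jx,\mu).
\end{equation}
The first part of the next lemma can be found in \cite{ADR}. The second is Mehler's formula, see e.g. \cite{MM16}.

\begin{lem}\label{facts}
\emph{(i)} If $F\in\mathscr S(\R^2)$, then $F(L,U)f=f*K$ with $K\in\mathscr S(\HH)$, and the map $F\mapsto K$ is continuous.

\emph{(ii)} For $\operatorname{Re}z>0$ the kernel $p_z$ of $e^{-zL}$ is given by
\[
\widehat p_z(\xi,\mu)=(\cosh z\mu)^{-n}\exp\big(-|\xi|^2\mu^{-1}\tanh z\mu\big).
\]
\end{lem}

\begin{defn}
Fix an even $\varphi_0\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$, and put $\varphi_k:=\varphi_0(2^{-k}\cdot)-\varphi_0(2^{1-k}\cdot)$ for $k\geq1$. The Besov and Sobolev norms are
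\[
\|f\|_{B^s_{p,p}}:=\Big(\sum_{k\geq0}2^{ksp}\|\varphi_k(\sqrt L)f\|_p^p\Big)^{1/p},\qquad \|f\|_{L^p_s}:=\|(1+L)^{s/2}f\|_p .
\]
\end{defn}

For $p\geq2$ one has $\|f\|_{B^s_{p,p}}\lesssim\|f\|_{L^p_s}$. This follows by interpolation between $p=2$ and $p=\infty$, where it is a consequence of Lemma \ref{facts} and dilation.

\begin{defn}\label{defW}
Given $\beta\in C_c^\infty((0,\infty)\times\R)$ and $\lambda\geq1$, the localised propagator is
\[
W_t:=e^{it\sqrt L}\,\beta(\sqrt L/\lambda,U/\lambda),
\]
and $K_t$ is its convolution kernel. We call $\beta$ \emph{separated} if its support does not meet $\{\mu=0\}$. An interval $I$ of length at most $t_0$ is \emph{admissible} if $I\subset[-t_0,t_0]$ or if $\beta$ is separated.
\end{defn}

Here $t_0>0$ is a small constant depending only on $\supp\beta$, which will be decreased finitely many times. The adjoint $W_t^*$ is the localised propagator for $\overline\beta$ at time $-t$. If $\beta$ is separated, $\widetilde W_t$ denotes the propagator of a separated cut-off that equals one on $\supp\beta$.

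We shall need the decoupling theorem for the cone \cite[Theorem 1.2]{BD}. Let $q$ be a quadratic form on $\R^k$ and $Q\geq1$. We say that functions $F_i$ on $\R^{k+2}$ form a \emph{$(q,Q)$-family} if $\widehat F_i$ is supported within distance $O(Q^{-2})$ of
\[
\{r(1,v,q(v)):\ r\approx1,\ |v-v_i|\lesssim Q^{-1}\},
\]
where $|v_i|\lesssim1$ and each ball of radius $Q^{-1}$ contains $v_i$ for $O(1)$ indices $i$.

\begin{thm}[Bourgain--Demeter]\label{BDthm}
If $q(v)=|v|^2$ and $p\geq2(k+2)/k$, then every $(q,Q)$-family satisfies
\[
\Big\|\sum_iF_i\Big\|_p\lesssim Q^{\frac k2-\frac{k+2}p+\eps}\Big(\sum_i\|F_i\|_p^2\Big)^{1/2}.
\]
\end{thm}

Finally we record the usual stationary phase bound. Suppose that $\Phi$ is real with bounded derivatives, and that $A$ has bounded support and satisfies $|\partial^\alpha A|\lesssim\Lambda^{|\alpha|/2}$. If $k$ eigenvalues of $\nabla^2\Phi$ are bounded away from zero near $\supp A$, then
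\begin{equation}\label{statph}
\Big|\int e^{i\Lambda\Phi(\eta)}A(\eta)\dd\eta\Big|\lesssim\Lambda^{-k/2},\qquad\Lambda\geq1 .
\end{equation}

\section{The short-time propagator and its Seeger--Sogge--Stein decomposition}\label{short}

For short times, Mehler's formula produces an explicit Fourier integral representation. A related construction for general sub-Laplacians is given in \cite{MMNG}.

\begin{lem}\label{parametrix}
For $|t|\leq t_0$ one has
\[
\widehat K_t(\eta)=e^{iS(t,\eta)}A(t,\eta/\lambda)+\widehat E_t(\eta),
\]
where $E_t$ is negligible. The amplitude $A$ has derivatives bounded uniformly in $\lambda$, its $\eta$-support lies in a fixed compact set $\Omega\subset\{\xi\neq0\}$, and
\begin{equation}\label{ampl}
A(t,\eta)=\beta(|\xi|,\mu)+O(|t|+\lambda^{-1}).
\end{equation}
On a conic neighbourhood of $\Omega$ the phase is
\begin{equation}\label{phase}
S(t,\eta)=t|\xi|\,\Sigma(t\mu/|\xi|),\qquad\Sigma(y)=1+y^2/24+O(y^4),
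\end{equation}
with $\Sigma$ real and smooth near zero.
\end{lem}

\begin{proof}
Put $z=\lambda^{-2}-is/\lambda$. Fourier inversion in the variable $\tau^2$ gives
\[
W_t=\int G(s,U/\lambda)\,e^{-zL}\dd s,\qquad G(s,\mu):=\frac\lambda\pi\int e^{i\lambda(t\tau-s\tau^2)}\beta(\tau,\mu)e^{\tau^2}\tau\dd\tau .
\]
Choose $\chi\in C_c^\infty(\R)$, equal to one near zero, such that $|s\mu|\leq1/2$ on the support of $\chi(s)\beta(\tau,\mu)$. If $t_0$ is small, integration by parts shows that $G$ and its $\mu$-derivatives are $O((\lambda|s|)^{-N})$ on $\supp(1-\chi)$. By Lemma \ref{facts}(i), this part of the integral has a negligible kernel.

By Lemma \ref{facts}(ii), $\widehat p_z(\lambda\eta)$ is the product of $\exp(i\lambda|\xi|^2\mu^{-1}\tan\mu s)$ and
\[
\cos^{-n}\big(\mu(s+i/\lambda)\big)\exp\Big(-|\xi|^2\int_0^1\cos^{-2}\big(\mu(s+ir/\lambda)\big)\dd r\Big).
\]
The real part of the last integral is $\lambda\mu^{-1}\operatorname{Im}\tan(\mu(s+i/\lambda))\gtrsim1$. Hence the displayed factor is smooth and rapidly decreasing in $\xi$, uniformly in $\lambda$. The remaining part of $\widehat K_t(\lambda\eta)$ is thus $\lambda$ times an oscillatory integral in $(s,\tau)$, with parameter $\lambda$ and phase
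\[
t\tau-s\tau^2+|\xi|^2\mu^{-1}\tan\mu s .
\]
For $|\xi|$ outside a compact subset of $(0,\infty)$ it is negligible, by integration by parts in $s$. For the other $\xi$, the critical point equations are
\[
\tau=|\xi|/\cos\mu s,\qquad t=2s|\xi|/\cos\mu s .
\]
For small $t_0$ they have exactly one solution with $s\in\supp\chi$, and the Hessian determinant there is $-4\tau^2(1+\mu s\tan\mu s)\neq0$. Stationary phase with parameters gives the stated representation, with $S$ the critical value. The leading term at $t=0$ gives \eqref{ampl}.

Finally, $S(0,\eta)=0$ and $\partial_tS=|\xi|/\cos\alpha$, where $\alpha$ solves $2\alpha/\cos\alpha=t\mu/|\xi|$. Integration in $t$ yields \eqref{phase}.
\end{proof}

We extend $S$ smoothly to $\eta\neq0$ by means of a homogeneous cut-off. Near $\Omega$, the function $S/t$ is a small smooth perturbation of $|\xi|$, whose Hessian has rank $2n-1$. Using \eqref{statph} for $|w|\lesssim|t|$, and integration by parts otherwise, we obtain
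\begin{equation}\label{disp}
|K_t(w)|\lesssim\lambda^d(1+\lambda|t|+\lambda|w|)^{-(n-\frac12)},\qquad|t|\leq t_0 .
\end{equation}
Moreover, $K_t$ is negligible outside a ball of radius $O(t_0)$.

Let $\{e_\nu\}$ be a maximal $\lambda^{-1/2}$-separated set of unit vectors in $\R^d$. It has $O(\lambda^n)$ elements. Let $\{\chi_\nu\}$ be the usual associated partition of unity. Thus $\chi_\nu$ is homogeneous of degree zero, is supported in a cone $\Gamma_\nu$ of aperture $O(\lambda^{-1/2})$ about $e_\nu$, and satisfies $|\partial^\alpha\chi_\nu|\lesssim\lambda^{|\alpha|/2}$ on the unit sphere.

\begin{defn}
A function $m$ is a \emph{plate} with direction $e\in\mathbb S^{d-1}$ and centre $w_0$ if
\[
\widehat m(\eta)=e^{-iw_0\cdot\eta}\,\mathfrak b(\eta\cdot e/\lambda,\ \eta^\perp/\sqrt\lambda),
\]
where $\eta^\perp$ is the projection of $\eta$ on $e^\perp\simeq\R^{2n}$, and $\mathfrak b$ belongs to a fixed bounded subset of $C_c^\infty((0,\infty)\times\R^{2n})$.
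\end{defn}

Every plate satisfies
\begin{equation}\label{platebound}
|m(w)|\lesssim\lambda^{n+1}\big(1+\lambda|e\cdot(w-w_0)|+\lambda|w-w_0|^2\big)^{-N},\qquad\|m\|_1\lesssim1 .
\end{equation}
In this language, the kernel estimate of \cite{SSS} and \cite[Section 3]{IRS} reads as follows.

\begin{lem}\label{SSSlem}
Let $\Phi$ be real and homogeneous of degree one, with bounded derivatives on the unit sphere. Let $A$ lie in a bounded subset of $C_c^\infty(\R^d\setminus\{0\})$. Then $e^{i\Phi(\eta)}A(\eta/\lambda)\chi_\nu(\eta)$ is the Fourier transform of a plate with direction $e_\nu$ and centre $-\nabla\Phi(e_\nu)$.
\end{lem}

\begin{proof}
Write $\eta=\lambda r(e_\nu+\lambda^{-1/2}v)$ with $v\perp e_\nu$. By Euler's identity and Taylor's formula, $\Phi(\eta)-\nabla\Phi(e_\nu)\cdot\eta$ has bounded derivatives in $(r,v)$. The same is true of $A(\eta/\lambda)\chi_\nu(\eta)$.
\end{proof}

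\section{A second dyadic decomposition of the joint spectrum}\label{long}

On functions whose $U$-spectrum lies in $(0,\infty)$, define $\cN:=LU^{-1}$. Then $t\sqrt L=t\sqrt{\cN U}$ is a phase of degree one in the two variables $(\cN,U)$. We linearise it on sectors whose aperture depends on the time.

\begin{lem}\label{fan}
Let $\supp\beta\subset(0,\infty)^2$, $0\leq c\lesssim1$, $N\geq0$ and $t\in\R$. Put $h:=(\lambda\jap t)^{-1/2}$. Then, for $\kappa,\mu>0$,
\[
\frac{e^{it\sqrt{\kappa\mu}}\,\beta(\sqrt{\kappa\mu}/\lambda,\mu/\lambda)}{(1+(\kappa-c\mu)^2/\lambda)^N}=\sum_j\iint k_j(a,b)\,e^{i(a\kappa+b\mu)}\dd a\dd b .
\]
The sum is over $O(1/h)$ integers $j$. For each of them there is $r_j\approx1$ with $r_j^2=c+jh+O(h)$ such that, for all $M$,
\[
|k_j(a,b)|\lesssim\frac{(1+j^2/\jap t)^{-N}\,\lambda^2h}{(1+\lambda|ar_j^2+b-tr_j|+\lambda h|2ar_j-t|)^M}.
\]
In particular, $\|k_j\|_1\lesssim(1+j^2/\jap t)^{-N}$.
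\end{lem}

\begin{proof}
Insert a partition of unity $\sum_j\chi(h^{-1}(\kappa/\mu-c)-j)$ with $\chi\in C_c^\infty(\R)$. Let $r_j^2$ be a value taken by $\kappa/\mu$ on the support of the $j$th piece. Introduce the coordinates $\mu=\lambda y_1$ and $\kappa=r_j^2\mu+\lambda hy_2$, so that $y_1\approx1$ and $|y_2|\lesssim1$ on this support. Since $|t|\lambda h^2\leq1$, the phase
\[
t\sqrt{\kappa\mu}=t\lambda y_1\big(r_j^2+hy_2/y_1\big)^{1/2}
\]
differs from $t\lambda r_jy_1+t\lambda hy_2/(2r_j)$ by a function with bounded derivatives.

Next, $(\kappa-c\mu)^2/\lambda=(j'y_1+y_2)^2/\jap t$, where $j'=(r_j^2-c)/h=j+O(1)$. Hence the weight and all its $y$-derivatives are $O((1+j^2/\jap t)^{-N})$. As $a\kappa+b\mu=\lambda(ar_j^2+b)y_1+\lambda hay_2$, the bound follows by integration by parts in $y$.
\end{proof}

We next describe how $e^{i(a\cN+bU)}$ moves a plate. On $\R^{2n}\times\R^{2n}$ let $H(x,\omega):=|\omega+\frac12Jx|^2$, and let $R_a$ be the linear symplectic flow of the system $\dot x=-\partial_\omega H$, $\dot\omega=\partial_xH$. The vector $V=\omega+\frac12Jx$ satisfies $\dot V=-2JV$, and $\dot x=-2V$. Therefore $R_a$ is periodic in $a$.

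\begin{defn}
Let $Z=(x_0,\omega)$ with $|Z|\lesssim1$, and let $b\in\R$. A function $m$ is a \emph{packet} with parameters $(Z,b)$ if
\[
m^\mu(x)=\lambda^ne^{i\mu(b+\omega\cdot(x-x_0/2))}\,M(\mu/\lambda,\sqrt\mu\,(x-x_0)),
\]
where $M$ lies in a fixed bounded subset of $\mathscr S(\R^{1+2n})$, and its first variable is confined to a fixed compact subset of $(0,\infty)$.
\end{defn}

Fourier inversion in $\mu$ shows that a packet satisfies $\|m\|_1\lesssim1$, and more precisely
\begin{equation}\label{packetbound}
\begin{split}
|m(w)|&\lesssim\lambda^{n+1}(1+\lambda\Delta(w;Z,b))^{-N},\\
\Delta(w;Z,b)&:=|x-x_0|^2+|u+b+\omega\cdot(x-x_0/2)| .
\end{split}
\end{equation}

\begin{lem}\label{packets}
\emph{(i)} A plate with bounded centre and Fourier support in $\{\mu\gtrsim\lambda\}$ is a packet. If the centre is the origin, the parameters have the form $((0,\omega),0)$.

\emph{(ii)} If $m$ is a packet with parameters $(Z,b_0)$, then $e^{i(a\cN+bU)}m$ is a packet with parameters $(R_aZ,b_0+b)$, uniformly in $a,b\in\R$.

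\emph{(iii)} For such an $m$, the function $\lambda^{-1/2}(\cN-H(Z)U)m$ is a packet with parameters $(Z,b_0)$.
\end{lem}

\begin{proof}
For (i), let $\omega$ be a value of $\xi/\mu$ on $\supp\widehat m$, and write $\xi=\mu\omega+\sqrt\mu\,\Xi$. Then $\Xi$ is bounded on this support, and $(\omega,1)^\perp=O(\lambda^{-1/2})$. So $\mathfrak b$ becomes a bump function of $(\mu/\lambda,\Xi)$ with bounded derivatives, and it remains to invert the Fourier transform in $\xi$.

In the variable $X=\sqrt\mu\,x$, the operator $\cN$ acts on $m^\mu$ as $\mathbf H=|\Pi|^2$, where $\Pi=-i\nabla_X+\frac12JX$. This is the Weyl quantisation of $H$. It does not depend on $\mu$, and its spectrum is $\{n,n+2,\dots\}$. With the phase space translations $\pi(x_0,\omega)M(X):=e^{i\omega\cdot(X-x_0/2)}M(X-x_0)$, the definition of a packet reads
\[
m^\mu=\lambda^ne^{i\mu b_0}\,\pi(\sqrt\mu\,Z)M(\mu/\lambda,\cdot).
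\]
The covariance of the metaplectic representation \cite[Chapter 4]{Fo} says that $e^{ia\mathbf H}\pi(Z)=\pi(R_aZ)e^{ia\mathbf H}$. The operators $e^{ia\mathbf H}$ are periodic in $a$ and equicontinuous on $\mathscr S(\R^{2n})$. Since $R_a$ is linear, this proves (ii).

Conjugation by $\pi(\sqrt\mu\,Z)$ turns $\Pi$ into $\Pi+\sqrt\mu\,V$, where $V=\omega+\frac12Jx_0$. Thus the operator in (iii) replaces $M$ by $2(\mu/\lambda)^{1/2}V\cdot\Pi M+\lambda^{-1/2}\mathbf HM$, which is of the same kind.
\end{proof}

Combining the two lemmas gives our basic long-time estimate.

\begin{prop}\label{plategrowth}
If $\beta$ is separated and $m$ is a plate with bounded centre, then
\begin{equation}\label{growth}
\|W_tm\|_1\lesssim\jap t^{1/2},\qquad t\in\R .
\end{equation}
If $\beta$ is separated or $|t|\leq t_0$, then
\begin{equation}\label{kernelL1}
\|K_t\|_1\lesssim\lambda^n\jap t^{1/2}.
\end{equation}
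\end{prop}

\begin{proof}
Identify $\R^{2n}$ with $\mathbb C^n$. The automorphism $(x,u)\mapsto(\bar x,-u)$ fixes $L$ and reverses $U$, so a separated $\beta$ may be assumed to be supported in $(0,\infty)^2$. Multiplying $\widehat m$ by a suitable cut-off in $\mu/\lambda$ does not change $W_tm$, and makes $m$ a packet with some parameters $(Z,b_0)$.

Take $c=H(Z)$ and an integer $N\geq1$. By Lemma \ref{packets}(iii), the function $m_N:=(1+\lambda^{-1}(\cN-cU)^2)^Nm$ is a packet with the same parameters. Lemma \ref{fan} gives
\begin{equation}\label{superpos}
W_tm=\sum_j\iint k_j(a,b)\,e^{i(a\cN+bU)}m_N\dd a\dd b .
\end{equation}
By Lemma \ref{packets}(ii), $\|W_tm\|_1\lesssim\sum_j(1+j^2/\jap t)^{-N}\lesssim\jap t^{1/2}$.

For $|t|\leq t_0$, the bound \eqref{kernelL1} follows from Lemmas \ref{parametrix} and \ref{SSSlem}. For separated $\beta$ we first prove a cruder bound. Let $\widetilde\beta\in C_c^\infty((0,\infty)^2)$ equal one on $\supp\beta$. By periodicity and Lemma \ref{facts}(i), the kernel of $e^{ia\cN}\widetilde\beta(\sqrt L/\lambda,U/\lambda)$ has $L^1$ norm $O(\lambda^C)$, uniformly in $a$. Lemma \ref{fan} with $N=0$ therefore gives $\|K_t\|_1\lesssim\lambda^{C+1}\jap t^{1/2}$, and the same holds for the kernel of $\widetilde W_t$.

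Now $K_0=\sum_\nu m_\nu+E_0$, with $O(\lambda^n)$ plates $m_\nu$ centred at the origin. Hence
\begin{equation}\label{Ksum}
K_t=\sum_\nu\widetilde W_tm_\nu+\widetilde W_tE_0,\qquad\|\widetilde W_tE_0\|_1\lesssim\lambda^{-N}\jap t^{1/2},
\end{equation}
and \eqref{kernelL1} follows from \eqref{growth}.
\end{proof}

For the endpoint we also need to know where the kernel lives, that is, we need a long-time version of the influence set of \cite{SSS,IRS}. Fix a left-invariant Riemannian metric on $\R\times\HH$, and denote its balls by $B(z,\rho)$. Near the identity it is comparable to the Euclidean metric.

\begin{prop}\label{influence}
Let $I$ be admissible and $\lambda^{-1}\leq\rho\leq5$. Let $\mathfrak m$ be a complex measure on $I\times\HH$, supported in a ball of radius $\rho$ centred in $I\times\HH$. Then $G(w):=\int K_t(y^{-1}w)\dd\mathfrak m(t,y)$ satisfies
\[
\|G\|_1\lesssim\jap I^{1/2}\big(\rho^{1/2}\|G\|_2+\lambda^n(\lambda\rho)^{-N}\|\mathfrak m\|\big).
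\]
\end{prop}

\begin{proof}
By left invariance we may take the centre to be $(t_1,0)$. Write $T=\jap I$. By the Cauchy--Schwarz inequality, it suffices to find a set $E^*$ with $|E^*|\lesssim T\rho$ such that
\begin{equation}\label{tail}
\int_{\HH\setminus E^*}|K_t(y^{-1}w)|\dd w\lesssim T^{1/2}\lambda^n(\lambda\rho)^{-N}
\end{equation}
whenever $t\in I$ and $|t-t_1|+|y|\lesssim\rho$. Our set will be a union of boxes of thickness $C\rho$ on which $x$ is bounded. Left translation by $y$ moves their points by $O(\rho)$, so after increasing $C$ we need only treat $y=0$.

\smallskip\noindent\textbf{Step 1 -- Short times.}
Let $I\subset[-t_0,t_0]$. Up to a negligible term, $K_t$ is a sum of plates with directions $e_\nu$ and centres $-\nabla_\eta S(t,e_\nu)$. By \eqref{platebound}, each has $L^1$ norm $O((\lambda\rho)^{-N})$ outside the box
\[
\{w:\ |w+\nabla_\eta S(t_1,e)|^2+|w\cdot e+S(t_1,e)|\leq C\rho\},\qquad e=e_\nu .
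\]
By Taylor's formula, moving $e$ by $O(\rho^{1/2})$ only affects the constant $C$. Thus $O(\rho^{-n})$ boxes suffice, and each has measure $O(\rho^{n+1})$.

\smallskip\noindent\textbf{Step 2 -- Location of the kernel for separated $\beta$.}
As before, assume that $\supp\beta\subset(0,\infty)^2$. Apply \eqref{superpos}, with a large exponent, to each term of the sum in \eqref{Ksum}. The packet has parameters $((0,\omega),0)$, so $c=|\omega|^2$.

We discard the indices with $|j|h>\rho^{1/2}$, for which $j^2/\jap t>\lambda\rho$. For the other indices we discard the points $(a,b)$ at which
\[
\lambda|ar_j^2+b-tr_j|+\lambda h|2ar_j-t|>(\lambda\rho)^{1/2}.
\]
By Lemma \ref{fan}, the discarded parts of the $k_j$ have total $L^1$ norm $O(T^{1/2}(\lambda\rho)^{-N})$. For each remaining triple $(\omega,a,b)$ there is $r\approx1$ with
\begin{equation}\label{triples}
|r^2-|\omega|^2|\lesssim\rho^{1/2},\qquad|2ar-t_1|\lesssim(T\rho)^{1/2},\qquad|ar^2+b-t_1r|\lesssim\rho .
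\end{equation}
By \eqref{packetbound}, we get \eqref{tail} as soon as $E^*$ contains all the corresponding boxes
\[
P_\rho(\omega,a,b):=\{w:\ \Delta(w;R_a(0,\omega),b)\leq\rho\}.
\]

\smallskip\noindent\textbf{Step 3 -- Counting the boxes.}
We claim that $P_\rho(\omega,a,b)\subset P_{C\rho}(\omega',a',b')$ if
\begin{equation}\label{close}
|\omega-\omega'|+|a-a'|\lesssim\rho^{1/2},\qquad\big|b-b'+(a-a')|\omega|^2\big|\lesssim\rho .
\end{equation}
Fix $w\in P_\rho(\omega,a,b)$ and write $(x_a,\omega_a)=R_a(0,\omega)$. Regard $\ell=u+b+\omega_a\cdot(x-x_a/2)$ as a function of $(\omega,a,b)$. Its second derivatives are bounded, by periodicity, and
\[
\mathrm d\ell=\mathrm db+(x-x_a)\cdot\mathrm d\omega_a+\tfrac12(x_a\cdot\mathrm d\omega_a-\omega_a\cdot\mathrm dx_a).
\]
The last term vanishes on variations of $\omega$, because $R_a$ is symplectic and $\{x=0\}$ is Lagrangian. On $\partial_a$ it equals $H=|\omega|^2$, by Euler's identity. So under \eqref{close}, $\ell$ changes by $O(\rho)$ and $x_a$ by $O(\rho^{1/2})$. This proves the claim.

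Given \eqref{triples}, round $\omega$, $r$ and $a$ upwards to points $\omega'\in\rho^{1/2}\Z^{2n}$, $r'\in(\rho/T)^{1/2}\Z$ and $a'\in\rho^{1/2}\Z$. Put $b'=t_1r'-a'r'^2$. Since $|a|\lesssim T$,
\[
ar'^2+b-t_1r'=(ar^2+b-t_1r)+(2ar-t_1)(r'-r)+a(r'-r)^2=O(\rho).
\]
Hence $b-b'+(a-a')|\omega|^2=(a-a')(|\omega|^2-r'^2)+O(\rho)=O(\rho)$, and \eqref{close} holds.

There are $O(\rho^{-n})$ choices of $\omega'$. By \eqref{triples}, each allows $O(T^{1/2})$ choices of $r'$, and each of these allows $O(T^{1/2})$ choices of $a'$. The boxes $P_{C\rho}(\omega',a',b')$ therefore have total measure $O(T\rho)$.
\end{proof}

\section{Space-time estimates for the localised propagators}\label{spacetime}

In this section we show that $W_t$ satisfies the local smoothing estimate on every admissible interval $I$, with a constant that grows like $\jap I^\theta$.

\subsection{The estimate with an arbitrarily small loss}
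We first check that one flat direction does not worsen the $\ell^p$ decoupling constant when $p$ is large.

\begin{lem}\label{flat}
Let $q$ be a quadratic form on $\R^{d-1}$ with $\|q\|\lesssim1$ and with $d-2$ eigenvalues $\gtrsim1$. If $p\geq2d/(d-2)$, then every $(q,Q)$-family satisfies
\[
\Big\|\sum_iF_i\Big\|_p\lesssim Q^{2\sigma+\eps}\Big(\sum_i\|F_i\|_p^p\Big)^{1/p}.
\]
\end{lem}

\begin{proof}
After a linear change of variables, $q(v)=|v'|^2+c\,v_{d-1}^2$ with $v'\in\R^{d-2}$ and $|c|\lesssim1$. Denote the frequency variables by $(\zeta_0,\dots,\zeta_d)$. Let $F^j$ be the sum of those $F_i$ for which the last coordinate of $v_i$ lies in $[j/Q,(j+1)/Q)$.

The function $F^j$ is reproduced by a multiplier $\chi(\zeta_0,Q\zeta_{d-1}-j\zeta_0)$, where $\chi\in C_c^\infty((0,\infty)\times\R)$ is fixed. These $O(Q)$ multipliers have bounded overlap and are uniformly bounded on $L^\infty$. Interpolation between $L^2$ and $L^\infty$ gives
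\[
\Big\|\sum_jF^j\Big\|_p\lesssim Q^{2\theta}\Big(\sum_j\|F^j\|_p^p\Big)^{1/p}.
\]

Now fix $j$. On the support of $\widehat{F^j}$, the quantity $rv_{d-1}^2$ differs by $O(Q^{-2})$ from a linear function of $(\zeta_0,\zeta_{d-1})$, which we remove by a shear. We then freeze the variable dual to $\zeta_{d-1}$ and apply Theorem \ref{BDthm} with $k=d-2$. H\"older's inequality replaces the $\ell^2$ sum by an $\ell^p$ sum at the cost $Q^{(d-2)\theta}$, after which we integrate in the frozen variable. The total exponent is
\[
2\theta+\frac{d-2}2-\frac dp+(d-2)\theta+\eps=2\sigma+\eps .\qedhere
\]
\end{proof}

\begin{prop}\label{epsloss}
If $I$ is admissible and $2d/(d-2)\leq p<\infty$, then
\[
\|W_tf\|_{L^p(I\times\HH)}\lesssim\jap I^\theta\lambda^{\sigma+\eps}\|f\|_p .
\]
\end{prop}

\begin{proof}
By \eqref{kernelL1} and interpolation with $L^2$, we may assume that $\lambda$ is large. The proof has four steps. The first produces a Fourier integral operator, the next two decouple it, and the last sums the pieces.

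\smallskip\noindent\textbf{Step 1 -- Reduction to short times.}
If $\beta$ is separated, take $t_1\in I$ and $g:=\widetilde W_{t_1}f$. Otherwise take $t_1=0$ and $g:=f$. In both cases $W_{t_1+t}f=W_tg$, and we must estimate this for $|t|\leq t_0$. For $\gamma\in\HH$ put $g_\gamma(w):=g(\gamma w)$. Proposition \ref{plategrowth} and left invariance give
\begin{equation}\label{gbounds}
\|g\|_2\lesssim\|f\|_2,\qquad\|g\|_p\lesssim\lambda^n\jap I^\theta\|f\|_p,\qquad|\langle g_\gamma,m\rangle|\lesssim\jap I^{1/2}\|f\|_\infty
\end{equation}
for every plate $m$ with bounded centre.

Let $\psi(z)$, $z=(t,w)$, be a cut-off with small support which equals one near the origin. We decrease $t_0$ so that $\psi=1$ on $[-t_0,t_0]\times B_0$ for some ball $B_0\subset\HH$. By \eqref{conv} and Lemma \ref{parametrix}, $\psi W_tg=\sum_\nu T_\nu g+\psi\cdot(g*E_t)$, where
\[
T_\nu g(z):=\frac{\psi(z)}{(2\pi)^d}\int e^{i\phi(z,\eta)}A(t,\eta_x/\lambda)\chi_\nu(\eta)\widehat g(\eta)\dd\eta,\qquad\phi(z,\eta):=w\cdot\eta+S(t,\eta_x).
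\]
We omit the indices for which $T_\nu=0$.

\smallskip\noindent\textbf{Step 2 -- Decoupling at one scale.}
Let $Q\approx\lambda^\eps$ be a power of two. Let $\delta$ be dyadic, with $\delta\leq Q^{-2}$ and $\lambda\delta^2\geq Q^6$. For a dyadic cube $\tau\subset\R^d$ put $T_\tau:=\sum_{e_\nu\in\tau}T_\nu$. We claim that if $\tau$ has side $\delta$, then
\begin{equation}\label{onestep}
\|T_\tau g\|_p\lesssim Q^{2\sigma+\eps}\Big(\sum_{\tau'}\|T_{\tau'}g\|_p^p\Big)^{1/p}+\lambda^{-N}\|g\|_1,
\end{equation}
where $\tau'$ runs over the dyadic subcubes of side $\delta/Q$.

Fix a unit vector $e\in\tau$ and write $\eta=\lambda r(e+\delta v)$, with $v\perp e$, $|v|\lesssim1$ and $r\approx1$. Put $Y:=\nabla_\eta\phi(z,e)$. Since $Y=w$ at $t=0$, the pair $(t,Y)$ is a coordinate system on $\supp\psi$. We rescale it to
\[
y=(y_0,y',y_d):=(\lambda\,Y\cdot e,\ \lambda\delta\,Y^\perp,\ \lambda\delta^2t).
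\]
By Euler's identity and Taylor's formula,
\[
\phi=r\big(y_0+y'\cdot v+\lambda\delta^2\Psi\big),\qquad\Psi(t,Y,v):=\int_0^1(1-s)\,\nabla_\eta^2\phi(z,e+s\delta v)[v,v]\dd s,
\]
and $\Psi$ has bounded derivatives. It follows that
\begin{equation}\label{grad}
\nabla_y\phi=r(1,v,q_z(v))+O(\delta),\qquad|\partial_y^\alpha\phi|\lesssim(\lambda\delta^2)^{1-|\alpha|}\quad\text{for }|\alpha|\geq2 .
\end{equation}
Here $q_z(v):=\frac12\partial_t\nabla_\eta^2\phi(z,e)[v,v]$, with $\partial_t$ taken at fixed $Y$.

Since $\nabla^2_\eta\phi$ vanishes at $t=0$, \eqref{phase} shows that $2q_0$ is the Hessian of $|\xi|$ at $e$, restricted to $e^\perp$. This Hessian annihilates $e$ and has $d-2$ eigenvalues $\approx1$. So if $\supp\psi$ is small, every $q_z$ satisfies the hypothesis of Lemma \ref{flat}.

Take a smooth partition of unity $\{\psi_\square\}$ adapted to cubes $\square$ of side $Q^3$ in the variable $y$, and let $z_\square$ correspond to the centre of $\square$. By \eqref{grad}, the difference between $\phi$ and its linearisation at the centre has $y$-derivatives $O(Q^{-3|\alpha|})$ on $\supp\psi_\square$. Thus, for each $\eta$, the integrand of $\psi_\square T_{\tau'}g$ is a plane wave times a bump function at scale $Q^3$. Its Fourier transform in $y$ decays rapidly, at scale $Q^{-3}$, away from the point $r(1,v,q_{z_\square}(v))+O(Q^{-2})$.

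Consequently the functions $\psi_\square T_{\tau'}g$ form a $(q_{z_\square},Q)$-family, up to errors whose $L^p$ norms are $O(\lambda^{-N}\|g\|_1)$. We apply Lemma \ref{flat} and sum $p$th powers over the $O(\lambda^C)$ relevant cubes. This proves \eqref{onestep}.

\smallskip\noindent\textbf{Step 3 -- Iteration.}
The triangle inequality takes us to the scale $\delta=Q^{-2}$ at a cost $Q^C$, with $C=C(d)$. We then apply \eqref{onestep} until $\lambda\delta^2<Q^6$, which takes at most $1/\eps$ steps. A last use of the triangle inequality costs another $Q^C$. After renaming $\eps$, we have
\begin{equation}\label{decoupled}
\Big\|\sum_\nu T_\nu g\Big\|_p\lesssim\lambda^{\sigma+\eps}\Big(\sum_\nu\|T_\nu g\|_p^p\Big)^{1/p}+\lambda^{-N}\|g\|_1 .
\end{equation}

\smallskip\noindent\textbf{Step 4 -- Summation of the sectors and globalisation.}
By Lemma \ref{SSSlem}, $T_\nu g(z)=\langle g,m_{z,\nu}\rangle$, where $m_{z,\nu}$ is a plate with the bounded centre $\nabla_\eta\phi(z,e_\nu)$. Hence the part of $g$ outside a large fixed ball $B_1$ contributes only $O(\lambda^{-N}\int|g(w)|(1+|w|)^{-N}\dd w)$ to each $T_\nu g$. In particular, this integral may replace $\|g\|_1$ in \eqref{decoupled}.

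By \eqref{platebound} and Schur's test, the $T_\nu$ are uniformly bounded from $L^2(\R^d)$ to $L^2(\R^{1+d})$. The cones $\Gamma_\nu$ have bounded overlap, so $\sum_\nu\|T_\nu(1_{B_1}g_\gamma)\|_2^2\lesssim\|g_\gamma\|^2_{L^2(B_1)}$. Integrating in $\gamma$, we obtain the case $p=2$ of
\begin{equation}\label{sectorsum}
\Big(\int_\HH\sum_\nu\|T_\nu g_\gamma\|_p^p\dd\gamma\Big)^{1/p}\lesssim\jap I^\theta\|f\|_p .
\end{equation}
The case $p=\infty$ is the last bound in \eqref{gbounds}, and the other cases follow by interpolation.

Finally, left invariance gives
\[
\|W_tg\|^p_{L^p([-t_0,t_0]\times\HH)}\lesssim\int_\HH\|\psi W_tg_\gamma\|^p_p\dd\gamma .
\]
We apply \eqref{decoupled} to $g_\gamma$ and then use \eqref{sectorsum}. The error terms contribute $O(\lambda^{-N}\|g\|_p)$, which is acceptable by \eqref{gbounds}.
\end{proof}

\subsection{The estimate without loss}
If $n\geq2$, the decay exponent in \eqref{disp} exceeds one. This allows us to replace decoupling by the density argument of \cite{HNS}.

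\begin{prop}\label{noloss}
If $I$ is admissible, $n\geq2$ and $2(d-2)/(d-4)<p<\infty$, then
\[
\|W_tf\|_{L^p(I\times\HH)}\lesssim\jap I^\theta\lambda^{\sigma}\|f\|_p .
\]
\end{prop}

\begin{proof}
Put $\varkappa:=n-\frac12>1$, so that the condition on $p$ reads $1/(2\varkappa)<\theta<1/2$. Consider the adjoint $\mathcal Vg:=\int_IW_t^*g(t)\dd t$. The range of $p$ is open, and $\theta$ and $\sigma$ are affine in $1/p$. By real interpolation it is therefore enough to show that
\begin{equation}\label{restricted}
\|\mathcal Vg\|_{p'}\lesssim\jap I^\theta\lambda^\sigma|X|^{1/p'}\qquad\text{if }|g|\leq1_X,\ X\subset I\times\HH .
\end{equation}
Define the density
\[
\mathcal D(z):=\sup_{1\leq R\leq\lambda}R^{-1}\lambda^{d+1}|X\cap B(z,R/\lambda)| .
\]
Let $X_0:=X\cap\{\mathcal D\leq1\}$ and $X_j:=X\cap\{2^{j-1}<\mathcal D\leq2^j\}$ for $j\geq1$. Put $g_j:=g1_{X_j}$.

\smallskip\noindent\textbf{Step 1 -- The $L^2$ bound.}
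We show that
\begin{equation}\label{L2}
\|\mathcal V\tilde g\|_2^2\lesssim\lambda^{-1}2^{j/\varkappa}\|\tilde g\|_1\qquad\text{if }|\tilde g|\leq1_{X_j}.
\end{equation}
The left-hand side equals $\iint\langle W_{t'}W_t^*\tilde g(t),\tilde g(t')\rangle\dd t\dd t'$. Let $R_0:=2^{j/\varkappa}$. Since $W_t$ is bounded on $L^2$, the region $|t-t'|\leq R_0/\lambda$ contributes $O(R_0\lambda^{-1}\|\tilde g\|_2^2)$.

In the remaining region we use \eqref{disp} for the cut-off $|\beta|^2$, together with $\mathcal D\leq2^j$ on $X_j$. As $t_0$ is small, the kernel is negligible at distances larger than one. Summing over dyadic $R$, we bound this contribution by
\[
\|\tilde g\|_1\Big(\lambda^{-N}+\sum_{R\gtrsim R_0}\lambda^dR^{-\varkappa}\cdot2^jR\lambda^{-d-1}\Big)\lesssim\lambda^{-1}2^jR_0^{1-\varkappa}\|\tilde g\|_1 .
\]
This gives \eqref{L2}.

\smallskip\noindent\textbf{Step 2 -- The $L^1$ bound.}
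We show that
\begin{equation}\label{L1}
\|\mathcal Vg_j\|_1\lesssim\jap I^{1/2}\lambda^n2^{j(\frac1{2\varkappa}-\frac12)}|X| .
\end{equation}
For $j=0$ this follows from \eqref{kernelL1}. For $j\geq1$, Vitali's lemma provides disjoint balls $B_i=B(z_i,R_i/\lambda)$ whose fivefold dilates cover $X_j$, and which satisfy $\lambda^{d+1}|X\cap B_i|>2^{j-1}R_i$. In particular,
\[
R_i^d\gtrsim2^j,\qquad\sum_iR_i\lesssim2^{-j}\lambda^{d+1}|X| .
\]
Split $g_j=\sum_ig_{j,i}$ into disjointly supported pieces carried by the dilated balls. Proposition \ref{influence} and \eqref{L2} give
\[
\|\mathcal Vg_{j,i}\|_1\lesssim\jap I^{1/2}\Big(\lambda^{-1}2^{\frac j{2\varkappa}}R_i^{1/2}\|g_{j,i}\|_1^{1/2}+\lambda^n2^{-j}\|g_{j,i}\|_1\Big).
\]
Summing in $i$ by the Cauchy--Schwarz inequality yields \eqref{L1}.

\smallskip\noindent\textbf{Step 3 -- Conclusion.}
By H\"older's inequality,
\[
\|\mathcal Vg_j\|_{p'}\leq\|\mathcal Vg_j\|_1^{2\theta}\|\mathcal Vg_j\|_2^{2/p}\lesssim\jap I^\theta\lambda^\sigma2^{j(\frac1{2\varkappa}-\theta)}|X|^{1/p'}.
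\]
The sum over $j$ converges, and \eqref{restricted} follows.
\end{proof}

\section{Local smoothing in Besov and Sobolev spaces}\label{sum}

It remains to sum over the central frequencies and over the Littlewood--Paley pieces. This gives our main result.

\begin{thm}\label{mainthm}
Assume \eqref{range1} or \eqref{range2}. Then, for all $f\in\mathscr S(\HH)$,
\[
\|e^{it\sqrt L}f\|_{L^p([1,2]\times\HH)}\lesssim\|f\|_{B^s_{p,p}}\lesssim\|f\|_{L^p_s}.
\]
\end{thm}

\begin{proof}
Put $V_k(t):=e^{it\sqrt L}\varphi_k(\sqrt L)$ and $f_k:=\sum_{|j-k|\leq1}\varphi_j(\sqrt L)f$, so that $V_k(t)f=V_k(t)f_k$.

\smallskip\noindent\textbf{Step 1 -- Low frequencies.}
Split $(e^{it\tau}-1)\varphi_0(\tau)$ into dyadic pieces $\tau\approx2^{-j}$, $j\geq0$. By dilation and Lemma \ref{facts}(i), their kernels have $L^1$ norm $O(2^{-j})$. Hence $V_0(t)$ is bounded on $L^p$, uniformly for $|t|\leq2$.

\smallskip\noindent\textbf{Step 2 -- Summation over the central frequency.}
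Let $k\geq1$. For $\tau>0$ put $\beta^0(\tau,\mu):=\varphi_1(2\tau)\varphi_0(\mu/8)$ and $\beta^1(\tau,\mu):=\varphi_1(2\tau)\varphi_3(\mu)$. The second cut-off is separated. Choose $l_0\geq0$ so that $2^{1-l_0}$ is at most the constant $t_0$ belonging to $\beta^0$. Into $V_k(t)$ we insert
\[
1=\varphi_0(2^{-k+l_0-3}U)+\sum_{l>-l_0}\varphi_3(2^{-k-l}U).
\]
The terms with $l>k$ vanish because $|U|\leq L$. After dilation we obtain
\begin{equation}\label{lsum}
V_k(t)=\sum_{l=-l_0}^kD_{2^l}\,W^{k,l}_{2^lt}\,D_{2^l}^{-1}.
\end{equation}
Here $W^{k,l}$ is the localised propagator with $\lambda=2^{k-l}$, whose cut-off is $\beta^0$ if $l=-l_0$ and $\beta^1$ otherwise.

The interval $[2^l,2^{l+1}]$ is a union of $O(2^l)$ admissible intervals. Averaging Proposition \ref{epsloss} over them gives
\begin{equation}\label{dyadic}
\|V_k(t)f\|_{L^p([1,2]\times\HH)}\lesssim\sum_{l\geq-l_0}2^{l\theta}2^{(k-l)(\sigma+\eps)}\|f\|_p\lesssim2^{k(\sigma+\eps)}\|f\|_p .
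\end{equation}
The series converges because $\sigma-\theta=(2n-1)\theta-1/p>0$ in both of our ranges. Summation in $k$ now proves the theorem under \eqref{range1}.

From here on we assume \eqref{range2}. Then Proposition \ref{noloss} gives \eqref{dyadic} with $\eps=0$.

\smallskip\noindent\textbf{Step 3 -- Averages over balls.}
Let $\mathcal B(w,r)$ denote Carnot--Carath\'eodory balls, and let $\avg$ denote the mean value. For $0\leq j\leq k$ define
\[
M_{k,j}F(w):=\sup_{r\geq2^{j-k}}\ \avg_{\mathcal B(w,r)}|F| .
\]
We claim that, for some $c=c(p)>0$,
\begin{equation}\label{gain}
\|M_{k,j}V_k(t)f\|_{L^p([1,2]\times\HH)}\lesssim2^{k\sigma-cj}\|f\|_p .
\end{equation}
Without the factor $2^{-cj}$, this holds throughout the open range of $p$, by \eqref{dyadic} and the maximal theorem. By interpolation it is enough to prove the bound $2^{kn-j}\|f\|_\infty$ for $p=\infty$.

Consider a localised propagator $W_t$ and a horizontal disc $\{(x,0):|x|\leq\rho\}$, where $\lambda^{-1}\leq\rho\leq1$. The mean of $|W_tf|$ over the disc equals $\langle f,W_t^*\mathfrak m\rangle$, for a measure $\mathfrak m=g_0(x)\,\delta_0(u)$ on the disc with $|g_0|\lesssim\rho^{-2n}$. Since $W_t^*$ only retains central frequencies $O(\lambda)$, we have $\|W_t^*\mathfrak m\|_2\lesssim\lambda^{1/2}\rho^{-n}$. By Proposition \ref{influence}, the mean is at most
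\[
C\jap t^{1/2}\lambda^n(\lambda\rho)^{\frac12-n}\|f\|_\infty .
\]
The same bound holds on every left translate of the disc. Averaging over translates, we obtain it on every ball $\mathcal B(w,r)$ with $r\geq\rho$.

We apply this to the terms of \eqref{lsum}, with $\rho=\min(2^{l+j-k},1)$. As $n\geq2$,
\[
\|M_{k,j}V_k(t)f\|_\infty\lesssim2^{kn}\sum_{l=-l_0}^k\min(2^{j+l},2^k)^{\frac12-n}\|f\|_\infty\lesssim2^{kn-j}\|f\|_\infty ,
\]
which proves \eqref{gain}.

\smallskip\noindent\textbf{Step 4 -- Summation at the endpoint.}
Fix $t$, and let $F$ be a finite sum of the functions $F_k:=V_k(t)f_k$, $k\geq1$. We estimate the mean oscillation of $F$ over $\mathcal B(w,2^{-i})$, $i\in\Z$.

The function $F_k$ is reproduced by convolution with a Schwartz function at scale $2^{-k}$. So if $k\leq i$, its horizontal gradient is $O(2^kM_{k,0}F_k(w))$ on the ball, and its oscillation is $O(2^{k-i}M_{k,0}F_k(w))$. If $k>i$, the mean of $|F_k|$ is at most $M_{k,j}F_k(w)$ with $j=\min(k-i,k)$, and different $k$ give different $j$. Thus the sharp maximal function satisfies
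\[
F^\sharp\lesssim\sum_{j\geq0}\sup_{k\geq j}M_{k,j}F_k\leq\sum_{j\geq0}\Big(\sum_{k\geq j}(M_{k,j}F_k)^p\Big)^{1/p}.
\]
The Fefferman--Stein inequality $\|F\|_p\lesssim\|F^\sharp\|_p$ holds on $\HH$, which is a space of homogeneous type of infinite measure \cite{Ma}. Integrating in $t$ and using \eqref{gain}, we get
\[
\|F\|_{L^p([1,2]\times\HH)}\lesssim\sum_{j\geq0}2^{-cj}\Big(\sum_k2^{k\sigma p}\|f_k\|_p^p\Big)^{1/p}\lesssim\|f\|_{B^\sigma_{p,p}} .\qedhere
\]
\end{proof}

\section{Sharpness and a restriction on the exponent}\label{sharp}

A wave that focuses at a point shows that the regularity in Theorem \ref{mainthm} cannot be lowered. The flat direction of the light cones produces a second example, which stays focused for a longer time.

\begin{thm}\label{necessary}
Let $2\leq p<\infty$. If \eqref{main} holds, then
\[
s\geq\sigma(p)+\frac23\max\Big(0,\ \frac{d-1}p-\frac{d-2}2\Big).
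\]
In particular, \eqref{main} fails for some $s>\sigma(p)$ whenever $p<2(d-1)/(d-2)$.
\end{thm}

\begin{proof}
Fix $\beta$ equal to one near $(1,0)$, and let $\lambda^{-1/3}\leq\alpha\leq1$. Write $\xi=(\xi_1,\xi')$ and $x=(x_1,x')$. Take a nonzero bump function $\mathfrak b\geq0$ with small support near $(1,0,0)$, and set
\[
\widehat g(\eta):=\mathfrak b\Big(\frac{\xi_1}\lambda,\frac{\xi'}{\alpha\lambda},\frac\mu\lambda\Big),\qquad f:=W_{-t_0}g,\qquad\Lambda:=\lambda^d\alpha^{d-2}.
\]
After a fixed dilation, \eqref{main} implies
\begin{equation}\label{test}
\|W_tg\|_{L^p([-t_0/3,\,t_0/3]\times\HH)}\lesssim\lambda^s\|f\|_p .
\end{equation}
We estimate both sides by means of \eqref{conv} and Lemma \ref{parametrix}.

Clearly $\|f\|_2\lesssim\Lambda^{1/2}$, and $f=g*K_{-t_0}$ is negligible outside a bounded set. By \eqref{phase}, at $\mu=0$ the Hessian of $S(-t_0,\cdot)$ is block diagonal. Its $\xi$-block has rank $d-2$, and $\partial_\mu^2S=-t_0^3/(12|\xi|)\neq0$. So $d-1$ eigenvalues stay away from zero if $\supp\mathfrak b$ is small. The map $\eta\mapsto\eta_x$ is linear and invertible, and $\alpha^{-1}\leq\lambda^{1/2}$. Hence \eqref{statph} gives $\|f\|_\infty\lesssim\lambda^{(d+1)/2}$, and therefore
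\[
\|f\|_p\lesssim\Lambda^{1/p}\lambda^{(d+1)\theta}.
\]

For a small $c>0$, consider the set where
\[
|t|\leq c(\lambda\alpha^2)^{-1},\qquad|x_1+t|+|u|\leq c\lambda^{-1},\qquad|x'|\leq c(\lambda\alpha)^{-1}.
\]
Its measure is comparable to $(\Lambda\lambda\alpha^2)^{-1}$. On this set $(Jx)_1=O((\lambda\alpha)^{-1})$, and $Jx=O(c\alpha)$ because $\lambda\alpha^3\geq1$. For $\eta\in\supp\widehat g$ it follows that $|\xi+\frac\mu2Jx|=\xi_1+O(\lambda\alpha^2)$. By \eqref{phase},
\[
w\cdot\eta+S(t,\eta_x)=(x_1+t)\xi_1+x'\cdot\xi'+u\mu+O(|t|\lambda\alpha^2+|t|^3\lambda)=O(c).
\]
The amplitude is close to one by \eqref{ampl}, so $|W_tg|\gtrsim\Lambda$ on this set.

Inserting the two bounds into \eqref{test}, we find
\[
\lambda^s\gtrsim\Lambda^{2\theta}\lambda^{-(d+1)\theta}(\lambda\alpha^2)^{-1/p}=\lambda^\sigma\alpha^{2((d-2)\theta-1/p)}.
\]
The choices $\alpha=1$ and $\alpha=\lambda^{-1/3}$ complete the proof.
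\end{proof}

\section{Applications to the Cauchy problem and to spectral multipliers}\label{appl}

We close with three consequences. The last is a multiplier theorem of the kind that \cite{MNSS} expected to follow from the conjecture.

\begin{thm}
\emph{(i)} Under \eqref{range1} or \eqref{range2}, the solution of \eqref{cauchy} satisfies
\[
\|v\|_{L^p([1,2]\times\HH)}\lesssim\|f_0\|_{B^s_{p,p}}+\|f_1\|_{B^{s-1}_{p,p}} .
\]

\emph{(ii)} If $2d/(d-2)\leq p<\infty$ and $a>(d-1)(\frac12-\frac1p)$, then
\[
\Big\|\sup_{1\leq t\leq2}|e^{it\sqrt L}f|\Big\|_p\lesssim\|f\|_{L^p_a}.
\]

\emph{(iii)} For the same $p$ and $a$, every $F$ supported in $[1/2,2]$ satisfies
\[
\sup_{r>0}\|F(r\sqrt L)\|_{L^p\to L^p}\lesssim\|\jap\cdot^a\widehat F\|_{L^{p'}(\R)} .
\]
\end{thm}

\begin{proof}
For (i), write $v=\cos(t\sqrt L)f_0+L^{-1/2}\sin(t\sqrt L)f_1$. The low frequency part is handled by Lemma \ref{facts}(i). The rest is covered by Theorem \ref{mainthm} and its complex conjugate.

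For (ii), apply the inequality $\sup|G|^p\lesssim\|G\|_p^p+\|G\|_p^{p-1}\|G'\|_p$ on $[1,2]$ to $G(t)=V_k(t)f(w)$, and integrate in $w$. By \eqref{dyadic}, the $k$th piece of the maximal operator has norm $O(2^{k(\sigma+1/p+\eps)})$. Since $\sigma+1/p=(d-1)\theta<a$, we may sum in $k$.

For (iii), dilation reduces matters to $r=1$. Take $\varphi\in C_c^\infty((0,\infty))$ equal to one on $[1/2,2]$, so that
\[
F(\sqrt L)f=\frac1{2\pi}\int\widehat F(t)\,e^{it\sqrt L}\varphi(\sqrt L)f\dd t .
\]
By dilation and Theorem \ref{mainthm}, the $L^p$ norm of $e^{it\sqrt L}\varphi(\sqrt L)f$ on $\{\jap t\approx2^k\}\times\HH$ is $O(2^{k(\sigma+1/p+\eps)}\|f\|_p)$. H\"older's inequality in $t$ and summation in $k$ give the result.
\end{proof}

\end{document}
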